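# Automorphic Ascent and the Discrete Spectrum of Classical Groups over Function Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a symplectic, special orthogonal or unitary group, not necessarily quasi-split, over a global function field of any characteristic. We prove that the transfer to $\mathrm{GL}_N$ of every representation in the discrete spectrum of $G$, cuspidal or residual, is a sum of pairwise distinct (conjugate) self-dual Speh representations. Hence no Hecke eigenvalues of the discrete spectrum are embedded in the continuous spectrum, as predicted by Arthur. We climb a tower of residual representations on larger groups, and control each of them through one unramified component. The method has features in common with the double descent of Ginzburg and Soudry.

## 0. Introduction

Let $F$ be the function field of a curve over $\mathbb F_q$, with adele ring $\mathbb A$. Let $G$ be a symplectic, special orthogonal or unitary group over $F$. Put $F'=F$ in the first two cases. In the third, let $F'$ be the quadratic extension defining $G$. By the theorems of V. Lafforgue [VL] and L. Lafforgue [LL], every irreducible subrepresentation $\pi$ of $L^2(G(F)\backslash G(\mathbb A))$ has a weak transfer $\Pi(\pi)$ to a general linear group $\mathrm{GL}_N$ over $F'$. It is an isobaric sum of cuspidal representations, which need not be unitary.

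Those theorems do not say which sums occur. Arthur's conjectures [A89] predict that the discrete spectrum is indexed by elliptic Arthur parameters. For function fields, see [VL, Sec. 12.2.2] and [GLR, Conj. 3.6.5]. In particular, $\Pi(\pi)$ should be a multiplicity free sum of self-dual Speh representations, and the Hecke eigenvalues of $\pi$ should not occur in the continuous spectrum. We will prove both statements.

Over number fields, these statements belong to the endoscopic classification [A13], [Mok], whose last prerequisite was supplied in [HD]. That proof rests on the stable twisted trace formula. Over function fields, globally generic cuspidal representations were studied by Lomelí [Lo]. Ciubotaru and Harris [CH] obtained Ramanujan-type statements under local hypotheses. The strongest general result that we know is the following.

**Theorem 0.1** ([O1], [O2]). *For a split semisimple group over $F$, every Langlands parameter occurring in V. Lafforgue's decomposition of the cusp forms comes from an Arthur parameter.*

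This theorem does not assert ellipticity, and it covers neither residual representations nor non-split groups. For everywhere unramified cusp forms on split groups, ellipticity was announced by Raskin, in joint work with Gaitsgory and Lafforgue (see the introduction of [O2]). We will not use these results.

Denote by $\Delta(\tau,b)$ the Speh representation of length $b$ attached to $\tau$. Denote by $\tau^*$ the contragredient of $\tau$, composed with Galois conjugation when $F'\ne F$. Our main theorem is

**Theorem 0.2.** *For every irreducible subrepresentation $\pi$ of $L^2(G(F)\backslash G(\mathbb A))$,*
$$\Pi(\pi)=\Delta(\tau_1,b_1)\boxplus\cdots\boxplus\Delta(\tau_r,b_r),\tag{0.1}$$
*where the $\tau_i$ are unitary and cuspidal, $\tau_i\cong\tau_i^*$, and the pairs $(\tau_i,b_i)$ are distinct.*

It has the following consequence.

**Theorem 0.3.** *No such $\pi$ has, at almost all places, the Satake parameters of a representation induced from a unitary representation in the discrete spectrum of a proper Levi subgroup.*

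Our method has features in common with the double descent of Ginzburg and Soudry [GS]. They use a pole of $L^S(s,\sigma\times\tau)$ to pass from a cuspidal representation $\sigma$ to a residual representation of a much larger group. A single unramified component of that representation restricts the possible poles [GS, Sec. 3]. It also forces unwanted constant terms to vanish [GS, Sec. 4–11]. They then come back down by a Fourier coefficient. We also pass to a residual representation of a larger group, but we iterate this step, and the doubling integrals are not needed. Our test at the unramified place is unitarity, where theirs is a bound on nilpotent orbits. We call this construction *ascent*.

Let us explain it in an example. Suppose that we wish to exclude $\Pi(\pi)=\Delta(\tau_1,2)\boxplus\tau\boxplus\tau$. The constant term of the Eisenstein series induced from $\tau|\det|^s\otimes\pi$ contains the factor
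$$L^S(s,\tau\times\tau^\vee)^2\,L^S(s-\tfrac12,\tau\times\tau_1^\vee).\tag{0.2}$$
We would like to obtain a contradiction from a double pole at $s=1$, but the last $L$-function may vanish there. So we first use the poles attached to $\tau_1$. Successive residues give square-integrable representations in which $\Delta(\tau_1,2)$ is replaced by $\Delta(\tau_1,4),\Delta(\tau_1,6),\dots,\Delta(\tau_1,B)$. The last factor in (0.2) becomes $L^S(s-\frac{B-1}2,\tau\times\tau_1^\vee)$. Over a function field, this is nonzero at $s=1$ for large $B$. The double pole is now visible, and we show that it is impossible. The main work, in Sec. 4, 5, is to prove that the residues remain square-integrable when $\pi$ is not cuspidal.

Several ideas are borrowed. Pulling the blocks of a parameter far apart is Mœglin's device in the theory of local packets [M11]. Residues which replace $(\tau,b)$ by $(\tau,b+2)$ are studied in [M08] and [JLZ]. Simple poles are used to prove multiplicity freeness in the generic case [GRS]. The combination of [LL] with the spherical unitary dual appears in [CH].

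We do not prove all of Arthur's conjecture. It also prescribes the type of each $\tau_i$, orthogonal or symplectic, in terms of the parity of $b_i$. This is needed for (0.1) to factor through ${}^LG$, and we obtain it only in the tempered case (Cor. 2.2). We do not consider multiplicities.

## 1. Preliminaries and notation

**1. The groups**

Let $V$ be a non-degenerate symplectic, quadratic or Hermitian space over $F'$. Let $G(V)$ be $\mathrm{Sp}(V)$, $\mathrm{SO}(V)$ or $\mathrm U(V)$, respectively. Correspondingly, $N$ is $\dim V+1$, $2[\frac{\dim V}2]$ or $\dim V$. Let $\mathbb H$ be the hyperbolic plane. We regard $\mathrm{SO}(\mathbb H)$ as $\mathrm{GL}_1$, and exclude it from the groups $G$ in our theorems. We denote by $P_{n_1,\dots,n_t}$ the standard parabolic subgroup with Levi part
$$\mathrm{GL}_{n_1}\times\cdots\times\mathrm{GL}_{n_t}\times G(V'),\tag{1.1}$$
where the general linear groups are over $F'$. A *discrete* representation is the space of smooth vectors of an irreducible subrepresentation of $L^2(G(F)\backslash G(\mathbb A))$.

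**2. Transfers**

Let $\mathcal C$ be the set of irreducible, unitary, cuspidal representations of all the groups $\mathrm{GL}_n(\mathbb A_{F'})$. Put $\nu=|\det|_{F'}$. Every irreducible cuspidal representation is uniquely of the form $\rho=\tau\nu^x$, with $\tau\in\mathcal C$ and $x$ real. We call $x$ its *exponent*, and write $n(\rho)=n(\tau)=n$. Then $\rho^*=\tau^*\nu^{-x}$.

We use the following facts from [LL, Théorèmes VI.9, VI.10 and Appendice B]. Each $\tau\in\mathcal C$ is tempered at every place. Let $S$ be a finite set of places, outside which $\tau,\tau'\in\mathcal C$ are unramified. Then $L^S(s,\tau\times\tau'^\vee)$ is a nonzero rational function of $q^{-s}$, finite and nonzero for real $s>1$. At $s=1$ it has a simple pole if $\tau\cong\tau'$, and is finite and nonzero otherwise.

A *transfer* of $\pi$ is a finite formal sum
$$\Pi(\pi)=\sum_{\tau,x}m_\pi(\tau,x)\,\tau\nu^x,\qquad m_\pi(\tau,x)\in\mathbb Z_{\ge0},\tag{1.2}$$
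whose Satake parameters are, at almost all places, the standard images of those of $\pi$. For unitary groups, this means standard base change. A transfer is unique, by [LL] and the Chebotarev theorem.

For cuspidal $\pi$ it exists. Indeed, [VL, Théorèmes 0.1, 12.3] attaches to $\pi$ a semisimple ${}^LG$-valued Galois parameter, compatible with the Satake parameters. We restrict it to $F'$, compose with the standard representation, and apply [LL] to the irreducible summands. For general discrete $\pi$, see (1.5) below.

Since $\bar\pi\cong\pi^\vee$, we have
$$m_\pi(\tau,x)=m_\pi(\tau,-x).\tag{1.3}$$
Define
$$d_\pi(\tau,x)=m_\pi(\tau,x)-m_\pi(\tau,x+1),\qquad D_\pi(x)=\sum_\tau n(\tau)\,d_\pi(\tau,x).$$
A *segment* is a string $\tau[y,z]=(\tau\nu^y,\tau\nu^{y+1},\dots,\tau\nu^z)$. Its *center* is $\frac{y+z}2$. When added to (1.2), it contributes $+1$ to $d(\tau,z)$ and $-1$ to $d(\tau,y-1)$. We identify $\Delta(\tau,b)$ with $\tau[-\frac{b-1}2,\frac{b-1}2]$.

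**3. Cuspidal data**

Let $\phi$ be an automorphic form on $G(\mathbb A)$. Restrict the normalized constant terms of the right translates of $\phi$ to the Levi part (1.1), and project them to the cusp forms. We get finite sums of cusp forms, lying in irreducible representations $\rho_1\otimes\cdots\otimes\rho_t\otimes\sigma$, multiplied by polynomials in the height [MW95, I.3]. The sequences $(\rho_1,\dots,\rho_t;\sigma)$ which occur are the *data* of $\phi$. A nonzero form has at least one datum, and only finitely many. The data of a discrete representation are those of any of its nonzero elements. We use the same language for $\mathrm{GL}_m$.

Suppose that $G$ is split and even orthogonal, and let $\theta$ be the outer automorphism which interchanges the last two simple roots. We use only the parabolic subgroups attached to flags in one fixed maximal isotropic subspace, and we count the data of $\phi\circ\theta$ among those of $\phi$. This accounts for all standard parabolic subgroups, and makes the statements below uniform. We never distinguish $\sigma$ from its conjugates by the full orthogonal group, as they have the same transfer.

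For a string $J=(\rho_1,\dots,\rho_j)$, with exponents $x_i$, put
$$n(J)=\sum n(\rho_i),\qquad \mathrm{wt}(J)=\sum n(\rho_i)x_i.$$
Call $\mathrm{wt}(J)/n(J)$ the *slope* of $J$. The slope of a segment is its center. Langlands' criterion [MW95, I.4.11] reads
$$\phi\in L^2\iff \mathrm{wt}(J)<0\ \text{ for every nonempty initial string }J\text{ of every datum of }\phi.\tag{1.4}$$
Similarly, consider a form on $\mathrm{GL}_m$ with a central character. It is square-integrable modulo the center, up to a twist, exactly when all proper nonempty initial strings of its data have smaller slope than the whole string. By [MW89], such a form is a sum of elements of twisted Speh representations, and each of its data is a segment.

If $(\rho_1,\dots,\rho_t;\sigma)$ is a datum of a discrete representation $\pi$, then $\pi$ is a subquotient of the corresponding induced representation. Hence
$$\Pi(\pi)=\sum_i(\rho_i+\rho_i^*)+\Pi(\sigma).\tag{1.5}$$

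**Lemma 1.1.** *Let $(J_0,J,J_1)$ be a datum of $\phi$. Here $J$ is either a string of consecutive $\mathrm{GL}$ entries, or a final part containing $\sigma$, in which case $J_1$ is empty. There is an automorphic form $\phi'$ on the group corresponding to $J$, having $J$ as a datum, such that $(J_0,J',J_1)$ is a datum of $\phi$ for every datum $J'$ of $\phi'$.*

*Proof.* Take the constant term of a suitable translate of $\phi$ along the parabolic subgroup with Levi factors corresponding to $J_0,J,J_1$. It is a finite sum of products of automorphic forms on these factors. In the outer variables, apply linear functionals which factor through the $J_0$-component and the $J_1$-component. Choose them so that the $(J_0,J,J_1)$-component is not killed. The result is $\phi'$. ∎

**4. Eisenstein series**

Let $\pi$ be a discrete representation of $G(V)$, $V\ne0$, and let $\tau\in\mathcal C$, $n=n(\tau)$. Put $H=G(V\oplus\mathbb H^n)$ and $P=P_n\subset H$. For a standard section $f_s$ of
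$$\mathrm{Ind}_{P(\mathbb A)}^{H(\mathbb A)}\ \tau\nu^s\otimes\pi,$$
let $E(f,s)$ be the corresponding Eisenstein series. It is rational in $q^{-s}$, and its Laurent coefficients are automorphic forms. The cuspidal part of its constant term along a standard parabolic subgroup $Q$ is
$$E(f,s)_Q^{\rm cusp}=\sum_w M(w,s)\,(f_s)_{Q_w}^{\rm cusp}.\tag{1.6}$$
See [BL, Sec. 2.3, Sec. 6]. Here $w$ runs over the Weyl elements which are positive on the positive roots of $M_P$, and for which $w^{-1}M_Qw$ is the Levi part of a standard parabolic subgroup $Q_w\subset P$.

Since $\tau$ is cuspidal, only those $Q_w$ whose Levi part contains $\mathrm{GL}_n$ contribute. The element $w$ keeps the order of the blocks coming from $G(V)$. It moves $\mathrm{GL}_n$ to some position among them, with or without a change of sign. Thus, at a real point $s_0$, we have the following.

**(E1)** Every datum of a Laurent coefficient of a term of (1.6) is obtained from a datum of $\pi$ by inserting $\tau\nu^{s_0}$ or $\tau^*\nu^{-s_0}$.

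**(E2)** Only two terms put the inserted entry first. One is the term $w=1$. It inserts $\tau\nu^{s_0}$ and is holomorphic. The other inserts $\tau^*\nu^{-s_0}$. It is the cuspidal part along $Q$ of $M(s)f_s$, where $M(s)$ is the standard intertwining operator attached to $P$.

We say that a finite set $S$ of places is *good* for $\pi$ if the following holds outside $S$: the group, $\pi$ and all the terms of $\Pi(\pi)$ are unramified, and the Satake parameters of $\pi$ and $\Pi(\pi)$ match. Assume this, and assume that $\tau$ and $f$ are unramified outside $S$. By the Gindikin–Karpelevich formula [Sh], the places outside $S$ contribute to $M(s)f_s$ the factor
$$\frac{L^S(s,\tau\times\Pi(\pi)^\vee)}{L^S(s+1,\tau\times\Pi(\pi)^\vee)}\cdot\frac{L^S(2s,\tau,R)}{L^S(2s+1,\tau,R)},$$
where $R$ is $\wedge^2$, $\mathrm{Sym}^2$ or an Asai representation. The second quotient is finite and nonzero for real $s\geq1$, since $\tau$ is tempered. The first quotient is
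$$r^S(s)=\prod_{\tau',x}L^S(s-x,\tau\times\tau'^\vee)^{d_\pi(\tau',x)}.\tag{1.7}$$

## 2. Statement of the main theorem

We will prove Theorem 0.2 in the following form.

**Theorem 2.1.** *Let $\pi$ be a discrete representation, $\tau\in\mathcal C$ and $x\ge0$. Then $d_\pi(\tau,x)$ is $0$ or $1$. If it is $1$, then $2x\in\mathbb Z$ and $\tau\cong\tau^*$.*

The proof occupies Sec. 3–6. Let us first deduce the theorems of the introduction.

For $x\ge0$ we have $m_\pi(\tau,x)=\sum_{j\ge0}d_\pi(\tau,x+j)$. Together with (1.3), this gives
$$\Pi(\pi)=\sum_{x\geq0,\ d_\pi(\tau,x)=1}\Delta(\tau,2x+1),$$
which is Theorem 0.2.

Next, by [MW89], an induced representation as in Theorem 0.3 has a transfer of the form
$$\sum_{j=1}^t\big(\Delta(\tau_j,p_j)+\Delta(\tau_j^*,p_j)\big)+\Pi(\pi'),\qquad t\ge1,$$
with $\tau_j\in\mathcal C$ and $\pi'$ discrete. By Theorem 2.1 for $\pi'$, every summand contributes non-negatively to $d(\cdot,x)$ for $x\ge0$. Suppose that this sum is $\Pi(\pi)$, and put $x=\frac{p_1-1}2$. Then $d_\pi(\tau_1,x)\ge1$, and $d_\pi(\tau_1,x)\ge2$ if $\tau_1\cong\tau_1^*$. Both alternatives contradict Theorem 2.1. This proves Theorem 0.3.

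**Corollary 2.2.** *Let $\pi$ be discrete, and tempered at infinitely many places. Then $\pi$ is cuspidal, it is tempered at almost all places, and every Galois parameter attached to it in* [VL] *has finite centralizer in $\hat G$.*

*Proof.* In (0.1), all $b_i$ must be $1$. Hence $\pi$ is tempered almost everywhere, and $D_\pi(x)=0$ for $x>0$. By Prop. 4.3 below, no datum of $\pi$ has a $\mathrm{GL}$ entry, so $\pi$ is cuspidal. Over $F'$, its parameter is a sum of distinct irreducible (conjugate) self-dual representations. The invariant form pairs each summand with itself. An element of the centralizer therefore acts on each summand by $\pm1$. ∎

## 3. A bound at one unramified place

The only information that we need on local components is the following consequence of the classification of the spherical unitary dual.

**Theorem 3.1** ([T], [MT, Theorem 0-8]). *Let $\pi_v$ be an irreducible, unitary, spherical representation of $\mathrm{GL}_N$, of a symplectic group, or of a split special orthogonal group, over $F_v$. Write the absolute values of the $N$ standard eigenvalues of its Satake parameter as $q_v^{-x}$. Then the multiset of the numbers $x$ is a union of progressions $\{y,y+1,\dots,z\}$ with $|y+z|<2$.*

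Indeed, according to these references, $\pi_v$ is induced from characters $\chi|\det|^\alpha$, with $\chi$ unitary and $|\alpha|<1$, and a negative spherical representation. The exponents of the latter form progressions centered at $0$.

The paper [MT] treats the full even orthogonal group, to which we may induce. It also excludes characteristic $2$, but this restriction is harmless. The Iwahori-fixed vectors of $\pi_v$ form a unitary module over a Hecke algebra which depends only on $q_v$ and the root datum. By [BM], [C], this module comes from a unitary representation over a field of characteristic $0$ with the same residue field.

**Proposition 3.2.** *Let $\pi$ be a discrete representation.*

1. *We have $D_\pi(x)\ge0$ for all $x\ge0$.*
2. *If $z\ge2$ and $D_\pi(z)>0$, then there is $z'>0$ with $D_\pi(z')>0$, $|z-z'|<2$ and $z+z'\in\mathbb Z$.*

*Proof.* Choose a place $v$, outside a good set, at which $G$ splits. Since the elements of $\mathcal C$ are tempered, $x$ occurs in the multiset of Theorem 3.1 with multiplicity $\mu(x)=\sum_\tau n(\tau)m_\pi(\tau,x)$. Every progression there has $y<1$ and $z>-1$. Hence, for $x\ge0$, the number of progressions ending at $x$ is $\mu(x)-\mu(x+1)=D_\pi(x)$. This proves (1).

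Similarly, the number of progressions beginning at $-x$ is $\mu(-x)-\mu(-x-1)$. By (1.3), this is also $D_\pi(x)$. For (2), take a progression $\{y,\dots,z\}$ ending at $z$, and put $z'=-y$. ∎

## 4. Constant terms of square-integrable forms

We start with a version of Langlands' combinatorial argument, which also underlies Franke's filtration [Fr].

**Lemma 4.1.** *Let $(J_0,J,J_1)$ be a datum of an automorphic form $\phi$, where $J$ is a string of $\mathrm{GL}$ entries. Then $\phi$ has a datum $(J_0,J',J_1)$, where $J'$ is a permutation of $J$ and is a concatenation of segments with non-increasing centers.*

*Proof.* We argue by induction on $n(J)$. Consider all the permutations $(K,K')$ of $J$, with $K$ nonempty, such that $(J_0,K,K',J_1)$ is a datum of $\phi$. Choose one for which the slope of $K$ is maximal and, subject to this, $n(K)$ is minimal.

Apply Lemma 1.1 to $K$. Take the component of the resulting form on $\mathrm{GL}_{n(K)}$ with cuspidal support $K$ [MW95, III.2.6]. Then take an eigenvector of the center in the span of its central translates. We obtain a nonzero form, each of whose data is a permutation $K_1$ of $K$ such that $(J_0,K_1,K',J_1)$ is a datum of $\phi$.

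By the choice of $K$, every proper nonempty initial string of $K_1$ has smaller slope than $K$. So this form is square-integrable modulo the center, up to a twist, and $K_1$ is a segment. Now apply the induction hypothesis to $K'$ in $(J_0,K_1,K',J_1)$. The first segment obtained has center at most that of $K_1$. Otherwise, it would form with $K_1$ an initial string of larger slope. ∎

**Corollary 4.2.** *If $\phi$ is square-integrable, then every initial string of a datum of $\phi$ is, as a multiset, a union of segments with negative centers.*

*Proof.* Rearrange the string by Lemma 4.1. The first segment has negative center, by (1.4). ∎

The next proposition uses the bound of Sec. 3 to force constant terms to vanish.

**Proposition 4.3.** *Let $\pi$ be discrete. If a datum of $\pi$ begins with $\rho=\tau\nu^{-x}$, then $x>0$ and $D_\pi(x)>0$.*

*Proof.* We have $x>0$ by (1.4). Consider all the initial strings $(\rho,J)$ of data of $\pi$, allowing $J$ to be empty. Choose one with $\mathrm{wt}(J)$ maximal and, subject to this, with $n(J)$ maximal.

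By Lemma 4.1, we may assume that $J$ is a concatenation of segments $\Delta_j=\tau_j[y_j,z_j]$ with non-increasing centers. The last center is non-negative, since otherwise deleting the last segment would increase $\mathrm{wt}(J)$. Thus, all the centers are non-negative.

Apply Lemma 1.1 to the part of the datum which follows $(\rho,J)$. We get a form $\phi'$ on a smaller group $G(V')$. By the choice of $J$, every nonempty initial string of a datum of $\phi'$ has negative weight. In particular, $G(V')\neq\mathrm{SO}(\mathbb H)$, since there $\theta$ changes the sign of the exponent. By (1.4), $\phi'$ is square-integrable. Let $\pi'$ be an irreducible summand of the representation that it generates. By (1.5),
$$\Pi(\pi)=\rho+\rho^*+\sum_j\big(\tau_j[y_j,z_j]+\tau_j^*[-z_j,-y_j]\big)+\Pi(\pi').$$

We compute the contributions to $D_\pi(x)$. That of $\rho+\rho^*$ is $n(\tau)$. That of $\Pi(\pi')$ is non-negative, by Prop. 3.2. (If $G(V')$ is trivial, this is obvious.) A segment contributes negatively only if it begins at $x+1$. This is impossible for $\tau_j^*[-z_j,-y_j]$, because $z_j\ge0$. Therefore
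$$D_\pi(x)\ge n(\tau)-n',\qquad n'=\sum_{y_j=x+1}n(\tau_j).\tag{4.1}$$
On the other hand, a segment $\Delta_j$ with $y_j=x+1$ has weight at least $(x+1)n(\tau_j)$, and all the other $\Delta_j$ have non-negative weight. By (1.4),
$$0>\mathrm{wt}(\rho,J)\ge-x\,n(\tau)+(x+1)\,n'.$$
Hence $n'<n(\tau)$, and (4.1) gives $D_\pi(x)>0$. ∎

## 5. On the residues of the Eisenstein series $E(f,s)$

In this section, $\pi$ is a discrete representation of $G(V)$, $V\neq0$, and $\tau\in\mathcal C$. We fix a real number $a\ge0$, put $s_0=a+1$, and assume that
$$D_\pi(x)=0\quad\text{for }a<x\le a+1.\tag{5.1}$$
Write $E(f,s)=\sum_j(s-s_0)^jE_j(f)$.

**Proposition 5.1.** *For $j<0$, the form $E_j(f)$ is square-integrable.*

*Proof.* The term $w=1$ of (1.6) does not contribute to $E_j(f)$. By (E1), (E2) and (1.4), the first entry of every datum of $E_j(f)$ has negative exponent.

Assume that $E_j(f)$ is not square-integrable. Then one of its data has an initial string of non-negative weight. By Lemma 4.1, it has a datum which begins with a segment $\Delta=\tau'[y,z]$ such that $y+z\ge0$. By the previous paragraph, $y<0$.

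By (E1), this datum is obtained from a datum of $\pi$ by inserting one entry. Suppose that this entry lies outside $\Delta$, or equals $\tau^*\nu^{-s_0}$. Then (1.4) for $\pi$ gives $\mathrm{wt}(\Delta)<0$, which is false. Thus, the inserted entry is $\tau\nu^{s_0}$, and it lies in $\Delta$. We conclude that $\tau'=\tau$, and that $\pi$ has a datum which begins with
$$\big(\tau[y,s_0-1],\ \tau[s_0+1,z]\big).\tag{5.2}$$
The first segment in (5.2) is nonempty, since $y<0$. The second must be empty. Otherwise, because of the gap at $s_0$, the string (5.2) could not be a union of segments with negative centers, contrary to Cor. 4.2.

So $z=s_0$, and $y+z\geq 0$ gives $-y\le a+1$. By (1.4), the first segment in (5.2) has negative center, so $-y>a$. Finally, Prop. 4.3 gives $D_\pi(-y)>0$. This contradicts (5.1). ∎

**Proposition 5.2.** *The series $E(f,s)$ has at most a simple pole at $s_0$. Assume that it has a pole, that $S$ is good for $\pi$, and that $\tau$ and $f$ are unramified outside $S$. Then $\tau\cong\tau^*$, and there is a discrete representation $\pi^+$ of $H(\mathbb A)$, for which $S$ is good, with*
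$$\Pi(\pi^+)=\Pi(\pi)+\tau\nu^{a+1}+\tau\nu^{-a-1}.\tag{5.3}$$

*Proof.* Suppose that the pole has order $e\ge2$. Choose a place $v$ at which $H$ splits and everything is unramified, and a place $u$ of $F'$ above $v$. Let $c$ and $c^*$ be the Satake parameters of $\tau_u$ and $\tau^*_u$. For $k\ge1$, let $T_k$ be the spherical Hecke operator at $v$ whose Satake transform is the trace of the $k$-th power in the standard representation. It acts on $E(f,s)$ by
$$\lambda_k(s)=\mathrm{tr}\,(q_v^{-s}c)^k+\mathrm{tr}\,(q_v^{s}c^*)^k+\text{const}.$$
Comparing Laurent coefficients, we get
$$(T_k-\lambda_k(s_0))E_{-e}(f)=0,\qquad (T_k-\lambda_k(s_0))E_{1-e}(f)=\lambda_k'(s_0)E_{-e}(f).$$
Both $E_{-e}(f)$ and $E_{1-e}(f)$ are square-integrable, by Prop. 5.1, and $T_k$ is a normal operator. Taking the inner product of the second identity with $E_{-e}(f)$, we find that $\lambda_k'(s_0)=0$. That is,
$$\mathrm{tr}\,(q_v^{-s_0}c)^k=\mathrm{tr}\,(q_v^{s_0}c^*)^k\quad\text{for all }k\ge1.$$
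Hence $q_v^{-s_0}c$ and $q_v^{s_0}c^*$ have the same eigenvalues. This is impossible, since the eigenvalues of $c$ and $c^*$ have absolute value $1$. So the pole is simple.

The residue is a square-integrable automorphic form, which is a spherical Hecke eigenform outside $S$. It generates a direct sum of discrete representations. Let $\pi^+$ be a summand in which it has a nonzero component. Outside $S$, the Satake parameters of $\pi^+$ match
$$\Pi(\pi)+\tau\nu^{s_0}+\tau^*\nu^{-s_0}.$$
Applying (1.3) to both $\pi$ and $\pi^+$, we get $\tau^*\cong\tau$. ∎

**Proposition 5.3.** *Let $S$ be good for $\pi$, with $\tau$ unramified outside $S$. Assume that the function $r^S(s)$ in (1.7) has a pole of order $e\ge1$ at $s_0$. Then $E_{-e}(f)\neq0$ for some $f$ which is unramified outside $S$.*

*Proof.* Let $U$ be the unipotent radical of $P$, and let $w_0$ be the Weyl element defining $M(s)$. For $v\in S$, choose a nonzero $f_v$ supported in $P(F_v)w_0^{-1}U_v$ and right invariant under $U_v$, where $U_v$ is a small compact open subgroup of $U(F_v)$. The local intertwining integral at the identity is then a fixed nonzero vector, times an exponential in $s$. Outside $S$, take the spherical vectors.

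With this choice, the normalized restriction of $M(s)f_s$ to the Levi part of $P$ is
$$h(s)\,r^S(s)\,\nu^{-s}\xi.$$
Here $\xi$ is a fixed nonzero element of $\tau^*\otimes\pi$ (with $\pi$ possibly conjugated by the full orthogonal group), and $h$ is holomorphic and nonzero at $s_0$. Consider the term of (1.6) coming from $M(s)f_s$, for a parabolic subgroup $Q$ along which $\xi$ has a cuspidal component. Its coefficient of $(s-s_0)^{-e}$ has a datum which begins with $\tau^*\nu^{-s_0}$.

By (E2), the polar coefficients of the other terms have data which begin with a first entry of a datum of $\pi$. Since $D_\pi(s_0)=0$, Prop. 4.3 shows that such an entry is never $\tau^*\nu^{-s_0}$. Hence there is no cancellation. ∎

## 6. The ascent, and the conclusion of the proof of Theorem 2.1

Fix a discrete representation $\pi$ of $G(V)$. We may assume that $V\neq 0$ and $\Pi(\pi)\ne0$. Let $\mathcal T\subset\mathcal C$ be the finite set of those $\tau$ which occur in $\Pi(\pi)$, and let $S$ be good for $\pi$.

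A nonzero rational function of $q^{-s}$ has only finitely many real zeros and poles. So there is $C\ge2$ such that
$$L^S(s,\tau\times\tau'^\vee)\ne0,\infty\qquad\text{for all real }s\le-C\text{ and all }\tau,\tau'\in\mathcal T.\tag{6.1}$$
Call $\pi'$ *adapted* if it is a discrete representation of some $G(V\oplus\mathbb H^k)$, the set $S$ is good for it, and only elements of $\mathcal T$ occur in $\Pi(\pi')$. The next proposition is one step of the ascent.

**Proposition 6.1.** *Let $\pi'$ be adapted, and let $a\ge0$. Assume that $d_{\pi'}(\tau,a)>0$, and that*
$$d_{\pi'}(\tau',x)\le0\qquad\text{for all }\tau'\text{ and all }a<x<a+C+1.\tag{6.2}$$
*Then $d_{\pi'}(\tau,a)=1$ and $\tau\cong\tau^*$. Moreover, there is an adapted $\pi^+$ such that*
$$d_{\pi^+}(\tau,a)=0,\qquad d_{\pi^+}(\tau,a+1)=1,$$
*and $d_{\pi^+}(\tau',x)=d_{\pi'}(\tau',x)$ for all other pairs with $x\ge0$.*

*Proof.* By Prop. 3.2(1), all the numbers in (6.2) are zero. In particular, (5.1) holds for $\pi'$. Consider the factors of (1.7), for $\pi'$, at $s=a+1$.

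- Those with $x<a$ are evaluated to the right of $1$, so they are finite and nonzero.
- Those with $a<x<a+C+1$ are absent.
- Those with $x\ge a+C+1$ are finite and nonzero, by (6.1).
- Those with $x=a$ are finite and nonzero, except when $\tau'=\tau$.

Thus, $r^S(s)$ has a pole of order exactly $d_{\pi'}(\tau,a)$. By Prop. 5.3 and Prop. 5.2, this order is $1$, we have $\tau\cong\tau^*$, and there is an adapted $\pi^+$ satisfying (5.3). In (5.3), the term $\tau\nu^{a+1}$ adds $1$ to $d(\tau,a+1)$ and subtracts $1$ from $d(\tau,a)$. The term $\tau\nu^{-a-1}$ changes $d(\tau,x)$ only for negative $x$. ∎

*Proof of Theorem 2.1.* Let $(\tau_1,a_1),\dots,(\tau_r,a_r)$ be the distinct pairs with $a_i\ge0$ and $d_\pi(\tau_i,a_i)>0$, arranged so that $a_1\ge\cdots\ge a_r$. Then $a_1$ is the largest exponent in $\Pi(\pi)$, and $d_\pi(\cdot,x)=0$ for $x>a_1$. Choose real numbers $A_i\in a_i+\mathbb Z$ such that
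$$A_r\ge a_1+2,\qquad A_i\ge A_{i+1}+C\quad(1\le i<r).\tag{6.3}$$
Let $\delta_{\tau,x}$ denote the characteristic function of the pair $(\tau,x)$. We claim that, for $0\le i\le r$, the following two statements hold.

(a) For $j\le i$, we have $d_\pi(\tau_j,a_j)=1$ and $\tau_j\cong\tau_j^*$.

(b) There is an adapted $\pi_i$ such that, on the pairs with $x\ge0$,
$$d_{\pi_i}=d_\pi-\sum_{j\le i}\delta_{\tau_j,a_j}+\sum_{j\le i}\delta_{\tau_j,A_j}.\tag{6.4}$$

For $i=0$, take $\pi_0=\pi$. Assume the claim for $i-1$. Starting with $\pi_{i-1}$, apply Prop. 6.1 with $\tau=\tau_i$, successively for $a=a_i,a_i+1,\dots,A_i-1$.

Let us check its hypotheses. At the first step, $d_{\pi_{i-1}}(\tau_i,a_i)=d_\pi(\tau_i,a_i)>0$. At each later step, the previous one gives $d(\tau_i,a)=1$. The only pairs with $x>a$ at which the current function $d$ is positive are the $(\tau_j,A_j)$, $j<i$. For these,
$$A_j\ge A_i+C\ge a+C+1.$$
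So (6.2) holds at every step. The first step gives (a), and the last step gives $\pi_i$. This proves the claim.

Now consider $\pi_r$. For $0\le x\le a_1$, (6.4) shows that $d_{\pi_r}(\tau,x)\le0$ for all $\tau$. By Prop. 3.2(1), these numbers all vanish. Hence
$$d_\pi=\sum_{i=1}^r\delta_{\tau_i,a_i}\quad\text{on the pairs with }x\ge0.$$

It remains to show that $2a_i\in\mathbb Z$. For $x\ge0$, we have $D_{\pi_r}(x)>0$ exactly when $x$ is one of the $A_i$. Apply Prop. 3.2(2) to $\pi_r$, with $z=A_i$. We obtain $j$ such that $|A_i-A_j|<2$ and $A_i+A_j\in\mathbb Z$. By (6.3), $j=i$. Thus $2A_i\in\mathbb Z$, and so $2a_i\in\mathbb Z$. This completes the proof of Theorem 2.1, and with it the proofs of Theorems 0.2 and 0.3. ∎
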